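# Weighted Bergman operators and $L^p$ bounds for the Szegő and Bergman projections on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Szegő and Bergman projections of every bounded convex domain in $\mathbb C^n$ are bounded on $L^p$ for $p$ in a neighborhood of $2$. No smoothness or finite type condition is imposed. We also obtain $L^p$ estimates with $p>2$ for the canonical solution of the $\bar\partial$-equation. Examples show that $p$ must be restricted in every dimension $n\ge2$, and that the admissible range shrinks to $\{2\}$ as $n\to\infty$.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a bounded convex domain and let $\sigma$ be the surface measure on $\partial\Omega$. The Hardy space $H^p$ is the closure of the holomorphic polynomials in $L^p(\sigma)$. The Szegő projection $S$ is the orthogonal projection of $L^2(\sigma)$ onto $H^2$, and the Bergman projection $P$ is the orthogonal projection of $L^2(\Omega)$ onto the holomorphic functions.

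The $L^p$ regularity problem asks whether these operators are bounded for $p\ne2$. McNeal and Stein [MS1, MS2] solved it for smooth convex domains of finite type. On general bounded pseudoconvex domains, both projections can be unbounded for every $p\neq2$ [Ze, EM, MZ]. We show that convexity alone excludes this. The unit ball is denoted by $\mathbb B$.

**Theorem 1.1.** *For $n\in\mathbb N$ and $t\ge1$, there is $p_0=p_0(n,t)>2$ such that*
$$\|Sf\|_{L^p(\sigma)}\le C(n,t)\|f\|_{L^p(\sigma)},\qquad p\in[p_0',p_0],$$
*for every convex domain with $\mathbb B\subseteq\Omega\subseteq t\mathbb B$.*

After a translation and a dilation, this applies to every bounded convex domain. For the Bergman projection, the range is explicit and depends on the dimension only.

**Theorem 1.2.** *If $\Omega\subset\mathbb C^n$ is a bounded convex domain and $\theta:=8n^2(1-2/p)^2<1$, then*
$$\|Pf\|_{L^p(\Omega)}\le(1-\theta)^{-1/2}\|f\|_{L^p(\Omega)}.$$

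Neither theorem extends to all $p\in(1,\infty)$.

**Theorem 1.3.** *For every $n\ge2$, there are a bounded convex domain in $\mathbb C^n$ and $p\in(2,\infty)$ with $1-2/p<5/\sqrt n$ such that $P(L^\infty)\not\subset L^p$. For this $p$, there is also a bounded convex domain in $\mathbb C^{n+1}$ with $C^\infty$ boundary on which $P$ is not bounded in $L^p$. The first statement holds for $S$ as well.*

**Remark.** Let $p_{\rm cr}(n)$ be the supremum of those $p$ for which $P$ is bounded on $L^p$ for all bounded convex domains in $\mathbb C^n$. For $n\geq 2$, we get
$$2<p_{\rm cr}(n)<\infty,\qquad \frac1{\sqrt8\,n}\le1-\frac2{p_{\rm cr}(n)}\le\frac5{\sqrt n}.$$
We do not determine the exact order in $n$, nor whether $p_0$ in Theorem 1.1 can be chosen independent of $t$.

The proof of Theorem 1.1 rests on the mechanism that Alexis, Aptekarev and Denisov [AAD] used for the Steklov problem. An orthogonal projection is recovered from a non-orthogonal one by inverting $I-Q$ with $Q$ antisymmetric. The inverse is a contraction in $L^2$, and interpolation carries the bound to nearby exponents. No smallness or compactness of $Q$ is needed, which is why smoothness can be dispensed with.

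In [AAD], the non-orthogonal projection is a Fourier projection. On a convex domain, the classical candidate is the Cauchy–Leray integral, but it can be unbounded even in $L^2$ [LS4]. We build a substitute with the help of the following weighted estimate.

**Definition.** For $z\in\Omega$, put $I(z)=\{v\in\mathbb C^n: z+\lambda v\in\Omega\text{ for all }\lambda\in\mathbb C,\ |\lambda|\le1\}$. For a form $\alpha=\sum\alpha_jd\bar z_j$, put $|\alpha|_*(z)=\sup_{v\in I(z)}|\sum\alpha_j(z)\bar v_j|$.

**Theorem 1.4.** *Let $\omega$ be a positive concave function on a bounded convex domain $\Omega$, and let $P_\omega$ be the orthogonal projection of $L^2(\omega)$ onto its holomorphic subspace $A^2_\omega$. There is $\delta_0(n)>0$ such that*
$$\|e^bP_\omega e^{-b}-P_\omega\|_{L^2(\omega)\to L^2(\omega)}\le C(n)\delta$$
*whenever $b$ is real, bounded, locally Lipschitz, and $|\bar\partial b|_*\le\delta\le\delta_0(n)$ a.e.*

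We record two consequences of these theorems.

**Corollary 1.5.** *For $p\in[p_0',p_0]$, the $L^2(\sigma)$ pairing identifies the dual of $H^p$ with $H^{p'}$, and these spaces form a complex interpolation scale.*

**Corollary 1.6.** *There is $p_1(n)>2$ with the following property. Let $\Omega\subset\mathbb C^n$ be a bounded convex domain, $2\le p\le p_1(n)$, and let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $|\alpha|_*\in L^p(\Omega)$. Then the solution of $\bar\partial u=\alpha$ with $Pu=0$ satisfies*
$$\|u\|_p\le C(n,p)\big\||\alpha|_*\big\|_p\le C(n,p)\operatorname{diam}(\Omega)\|\alpha\|_p.$$

**Previous results.** In addition to [MS1, MS2], boundedness for all $p\in(1,\infty)$ was proved by Lanzani and Stein on strongly pseudoconvex domains of class $C^2$ [LS2, LS3]. For planar Lipschitz domains, they obtained an interval around $2$ [LS1]. Zeytuncu's survey [Ze] asks whether $P$ has such an interval on every smooth bounded pseudoconvex domain. Theorem 1.2 answers this in the convex case, and without smoothness.

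For arbitrary bounded convex domains, Chen [Ch] proved that the Bergman kernel is integrable to a power greater than $2$ in each variable. Zimmer [Zi] developed their $L^2$ theory in the Bergman metric. We know of no earlier $L^p\to L^p$ bound with $p\ne2$, for either projection, that covers all convex domains in some dimension $n\geq 2$.

Békollé and Bonami [BB] showed that $P$ is unbounded for large $p$ on the Lie ball, which is a non-smooth convex domain of dimension $n\ge3$. Theorem 1.3 adds dimension two, smooth boundaries, and the collapse of the range. For $\bar\partial$, Polking [Po] proved $L^p$ estimates on convex domains in $\mathbb C^2$. On pseudoconvex domains they can fail when $p>2$ [FS].

The identity behind Lemma 2.1 goes back to Kerzman and Stein [KS], and stability of invertibility on interpolation scales to Shneiberg [Sh]. Theorem 1.4 is a counterpart of Theorem 1.2 in [AAD]. Berndtsson and Charpentier [BC] obtained related bounds for weights built from plurisubharmonic functions.

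Section 2 contains the interpolation lemma and the proof of Theorem 1.4. Theorem 1.1 and Corollary 1.5 are proved in Section 3, and Theorem 1.2 and Corollary 1.6 in Section 4. The examples are given in the appendix.

### 1.1. Notation

- We write $p'=p/(p-1)$. Lebesgue measure is $dV$, and $|E|$ is the volume of $E$.
- The set $I(z)$ is open, bounded, convex and balanced, so it is the unit ball of a norm $\|\cdot\|_z$.
- We put $B(z,s)=z+sI(z)$, and $E_sh(z)$ is the average of $h$ over $B(z,s)$. If $h$ is plurisubharmonic, then $h\le E_sh$.
- For a smooth strictly plurisubharmonic $\phi$, the length of a form in the metric $(\phi_{j\bar k})$ is $|\alpha|_\phi$, and $\Delta_\phi=\sum\phi^{j\bar k}\partial_j\bar\partial_k$.
- The constants in $\lesssim$ and $\sim$ may depend on $n$, on the exponents, and on the radii $s$. In Section 3 they may also depend on $t$, and in the appendix on the domain.

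## 2. Bergman projections depend continuously on a slowly varying weight

We first put the argument of [AAD] in abstract form. Their iteration is replaced here by a single Neumann series, a classical device.

**Lemma 2.1.** *Let $\nu$ be a finite measure, $T$ a bounded projection in $L^2(\nu)$, and $\Pi$ the orthogonal projection onto its range. Put $Q=T-T^*$. Then*
$$\Pi=(I-Q)^{-1}T^*,\qquad\|(I-Q)^{-1}\|_{L^2\to L^2}\le1.\tag{2.1}$$
*If $T$ has norm at most $K$ in $L^{p_*}$ and in $L^{p_*'}$ for some $p_*>2$, then $\Pi$ is bounded on $L^p$ for $p\in[p_0',p_0]$. Both $p_0>2$ and the bound depend only on $K$ and $p_*$.*

*Proof.* We have $T\Pi=\Pi$ and $\Pi T=T$. The second relation gives $T^*\Pi=T^*$, so $(I-Q)\Pi=T^*$. Since $Q^*=-Q$, (2.1) follows.

By duality and the Riesz–Thorin theorem, $Q$ has norm at most $a=2K$ in $L^p$ for $2\le p\le p_*$. Put $Z=(a^2+Q^2)/(1+a^2)$. In $L^2$ we have $-a^2\le Q^2\le0$, so the norm of $Z$ there is at most $a^2/(1+a^2)<1$. Its norm in $L^{p_*}$ is at most $2$. Hence its norm in $L^{p_0}$ is less than $1$ for some $p_0(K,p_*)>2$. As $I-Q^2=(1+a^2)(I-Z)$, we get
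$$\Pi=\frac1{1+a^2}\sum_{k\ge0}Z^k(I+Q)T^*,$$
and the series converges in $L^{p_0}$. Duality and interpolation give the other exponents. ∎

Next we turn to the geometry. Convexity gives
$$I(\tau z+(1-\tau)y)\supseteq\tau I(z),\qquad z\in\Omega,\ y\in\overline\Omega,\ 0<\tau\le1.\tag{2.2}$$
If $s=\|z'-z\|_z\in(0,1)$, then $z\pm(z'-z)/s\in\overline\Omega$. Using these two points as $y$, we obtain
$$(1-s)I(z)\subseteq I(z')\subseteq(1+s)I(z),\qquad 1-s\le\frac{\omega(z')}{\omega(z)}\le1+s\tag{2.3}$$
for every positive concave $\omega$. In particular, $z'\in B(z,s)$ implies $z\in B(z',s/(1-s))$. Fubini's theorem now gives
$$\int_\Omega(E_sh)\,k\,\omega\,dV\lesssim\int_\Omega h\,(E_{s/(1-s)}k)\,\omega\,dV,\qquad h,k\ge0,\quad s\le1/3.\tag{2.4}$$

We need two published results.

**Cheng–Yau theorem** [CY]. *A smooth bounded strongly pseudoconvex domain carries a smooth strictly plurisubharmonic function $\phi$ such that $\det(\phi_{j\bar k})=e^\phi$, $\phi\to+\infty$ at the boundary, and the metric $(\phi_{j\bar k})$ is complete.*

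**Donnelly–Fefferman estimate** ([DF]; see [Bł] for this form). *Let $\psi$ be plurisubharmonic on a pseudoconvex domain. Let $\varphi$ be smooth and strictly plurisubharmonic there, with $|\partial\varphi|_\varphi\le1$. For every $\bar\partial$-closed $(0,1)$-form $\alpha\in L^2_{\rm loc}$, there is $u$ with $\bar\partial u=\alpha$ and*
$$\int|u|^2e^{-\psi}dV\le4\int|\alpha|_\varphi^2e^{-\psi}dV.$$

The following lemma is proved by a concavity maximum principle in the spirit of Korevaar [Ko].

**Lemma 2.2.** *If $\Omega$ is smooth and strongly convex, then its Cheng–Yau potential satisfies $|\partial\phi|_\phi^2\le2n$. Moreover, $|\alpha|_\phi\lesssim|\alpha|_*$ for all $(0,1)$-forms.*

*Proof.* Assume $0\in\Omega$, and take $\tau_0,\tau_1>0$ with $\tau_0+\tau_1<1$. The function
$$\Psi(z,w)=\phi(\tau_0z+\tau_1w)-\tfrac12\phi(z)-\tfrac12\phi(w)$$
tends to $-\infty$ at the boundary of $\Omega\times\Omega$, so it attains its maximum at some $(z,w)$. Let $G,G_0,G_1$ be the Levi forms of $\phi$ at $\tau_0z+\tau_1w$, $z$, and $w$. Then
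$$G(\tau_0\xi+\tau_1\eta)\le\tfrac12G_0(\xi)+\tfrac12G_1(\eta),\qquad\xi,\eta\in\mathbb C^n.$$
Choose a basis $\{e_j\}$ in which $G_0$ and $G_1$ are diagonal, with entries $a_j$ and $b_j$. Taking $\xi=a_j^{-1/2}e_j$ and $\eta=b_j^{-1/2}e_j$ gives $G(e_j)\le\sqrt{a_jb_j}/(4\tau_0\tau_1)$. By Hadamard's inequality,
$$\det G\le(4\tau_0\tau_1)^{-n}\sqrt{\det G_0\det G_1}.$$
The equation for $\phi$ turns this into $\max\Psi\le-n\log(4\tau_0\tau_1)$. For $h=e^{-\phi/(2n)}$, it means that
$$h(\tau_0z+\tau_1w)\ge2\sqrt{\tau_0\tau_1h(z)h(w)}\qquad\text{for all }z,w\in\Omega.$$

By continuity, this also holds when $\tau_0+\tau_1=1$. Thus $(z,s)\mapsto s\,h(z/s)$ is midpoint log-concave on the cone over $\Omega$. It is continuous and homogeneous of degree one, so it is concave. Hence $-h$ is plurisubharmonic, which is the inequality $|\partial\phi|^2_\phi\le2n$.

Now let $\|v\|_z=1$. Then $z+\lambda v\in\partial\Omega$ for some $|\lambda|=1$. Take a complex affine function $\ell$ that vanishes at this point and has positive real part in $\Omega$. We have $|d\ell(v)|=|\ell(z)|\ge\operatorname{Re}\ell(z)$. Yau's Schwarz lemma [Ya] says that a holomorphic map from a complete Kähler manifold with Ricci curvature $-1$ to the hyperbolic half-plane has uniformly bounded differential. Applied to $\ell$, it gives $\sum\phi_{j\bar k}v_j\bar v_k\gtrsim1$. The second claim is the dual inequality. ∎

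With $\varphi=\phi/(2n)$, we can therefore solve $\bar\partial u=\alpha$ on a smooth strongly convex domain with
$$\int|u|^2e^{-\psi}dV\le8n\int|\alpha|^2_\phi e^{-\psi}dV.\tag{2.5}$$
An arbitrary bounded convex domain is exhausted by such domains, and $|\alpha|_*$ increases with the domain. Take $\psi=-\log\omega$ and pass to a weak limit. We conclude that, on every bounded convex domain, a closed form $\alpha$ with $|\alpha|_*\in L^2(\omega)$ has a solution in $L^2(\omega)$, and that
$$\|(I-P_\omega)u\|_{L^2(\omega)}\le C_1(n)\big\||\bar\partial u|_*\big\|_{L^2(\omega)}\tag{2.6}$$
whenever $u\in L^2(\omega)$ and the right-hand side is finite.

*Proof of Theorem 1.4.* For $s\in[-1,1]$, the operator $T_s=e^{sb}P_\omega e^{-sb}$ is a projection onto $e^{sb}A^2_\omega$. Let $\Pi_s$ be the orthogonal projection onto this space. Since $b$ is bounded, (2.1) shows that $\Pi_s$ is norm continuous in $s$.

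If $u\in e^{sb}A^2_\omega$, then $\bar\partial u=su\,\bar\partial b$. So (2.6) gives $\|(I-P_\omega)\Pi_s\|\le C_1\delta$. Assume $C_1\delta\le1/4$. For orthogonal projections with $\|(I-P_\omega)\Pi_s\|<1$, the norm $\|\Pi_s-P_\omega\|$ equals either $\|(I-P_\omega)\Pi_s\|$ or $1$ ([Ka], Theorem I.6.34). It is continuous and vanishes at $s=0$. Therefore
$$\|\Pi_s-P_\omega\|\le C_1\delta,\qquad|s|\le1.\tag{2.7}$$
We have $\Pi_1T_1=T_1$. Since $T_1^*=T_{-1}$, we also have $\Pi_{-1}T_1=\Pi_{-1}$. Subtracting, we get
$$T_1=\Pi_{-1}+(\Pi_1-\Pi_{-1})T_1.$$
Hence $\|T_1\|\le2$ and $\|T_1-P_\omega\|\le5C_1\delta$. We can take $\delta_0=1/(4C_1)$. ∎

To produce admissible weights, we use the iteration of Rubio de Francia [RdF]. Define
$$\mathcal Ah(z)=\frac{c_n}{|I(z)|}\int_\Omega(1-2\|y-z\|_z)_+\,h(y)\,dV(y),$$
where $c_n$ is chosen so that $\mathcal A1=1$. For $h\ge0$, we have $E_{1/3}h\lesssim\mathcal Ah\lesssim E_{1/2}h$.

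**Lemma 2.3.** *Let $\Lambda\ge2$ and $q\ge2$. Let $W$ be measurable and bounded between two positive constants. Put*
$$U=\sum_{k\ge1}\Lambda^{-k}\mathcal A^k(W^{q/2}),\qquad b=q^{-1}\log U.$$
*Then $b$ is bounded and locally Lipschitz, $|\bar\partial b|_*\le C(n)\Lambda/q$, and $\mathcal AW\le\Lambda e^{2b}$.*

*Proof.* Boundedness follows from $\mathcal A1=1$. Jensen's inequality gives $\mathcal AW\le(\Lambda U)^{2/q}\le\Lambda e^{2b}$.

Let $h\ge0$ be bounded, and let $s=\|z'-z\|_z$ be small. By (2.3), the kernels of $\mathcal A$ at $z$ and $z'$ differ by $O(s)/|I(z)|$, and both are supported in $B(z,\frac12+O(s))$. So $\mathcal Ah$ is locally Lipschitz and $|\bar\partial\mathcal Ah|_*\lesssim E_{1/2}h$.

Next, let $y\in B(z,\frac12)$ and $x\in\frac{z+y}2+\frac1{20}I(z)$. Then $\|x-z\|_z\le\frac3{10}$ and $\|y-x\|_x\le\frac37$. Integrating over these $x$ shows that $E_{1/2}h\lesssim\mathcal A^2h$. Consequently,
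$$|\bar\partial U|_*\le C(n)\sum_{k\ge1}\Lambda^{-k}\mathcal A^{k+1}(W^{q/2})\le C(n)\Lambda U.\qquad∎$$

## 3. Hardy spaces on a convex domain: a bounded projection onto $H^p$ and bounds for $S$

In this section, $\mathbb B\subseteq\Omega\subseteq t\mathbb B$. We write points of $\Omega$ as $z=r\zeta$ with $\zeta\in\partial\Omega$ and $0\le r<1$. Put $\pi(z)=\zeta$ and $\rho(z)=1-r$. The function $\rho$ is concave and $1$-Lipschitz, and (2.2) gives
$$I(z)\supseteq\rho(z)\mathbb B.\tag{3.1}$$
We have $dV=r^{2n-1}dr\,d\mu(\zeta)$, where $\sigma\le\mu\le t\sigma$. Functions on $\partial\Omega$ are extended to $\Omega$ as constants along rays. Define
$$\mathcal Gf(\zeta)=\Big(\int_0^1|f(r\zeta)|^2(1-r)r^{2n-1}dr\Big)^{1/2},\qquad\|f\|_{X_p}=\|\mathcal Gf\|_{L^p(\mu)}.$$
Then $X_2=L^2(\rho)$, and $X_{p'}$ is dual to $X_p$ in the pairing of $L^2(\rho)$.

**Lemma 3.1.** *The operator $MW(\zeta)=\sup_rE_{1/2}|W|(r\zeta)$ is bounded on $L^q(\mu)$ for $1<q\le\infty$.*

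*Proof.* It suffices to prove the weak type $(1,1)$ for $W\geq 0$. By (3.1), the averages with $r\le7/8$ are $O(\|W\|_1)$, so we consider only points with $\rho<1/8$. The set $\Sigma(z)=\pi(B(z,\frac12))$ is an open neighborhood of $\pi(z)$ in $\partial\Omega$. By (2.3),
$$E_{1/2}W(z)\lesssim\frac{\rho(z)}{|I(z)|}\int_{\Sigma(z)}W\,d\mu.\tag{3.2}$$

Suppose $\rho(z')\le\rho(z)$ and $\eta\in\Sigma(z)\cap\Sigma(z')$. Choose $y\in B(z,\frac12)$ and $y'\in B(z',\frac12)$ on the segment $[0,\eta]$. Then $\rho(y')\le3\rho(y)$ and $\rho(y)\le1/2$. So $y$ is a convex combination of $y'$ and one of the points $0,\eta$, in which $y'$ has weight at least $1/3$. By (2.2) and (2.3),
$$I(z')\subseteq2I(y')\subseteq6I(y)\subseteq9I(z).$$
For $x\in B(z',\frac12)$, join $\pi(x)$ to $z$ through the points $x,y',\eta,y$. By (3.1), each of the three radial steps has $\|\cdot\|_z$-length at most $3t/2$. The other two steps have lengths at most $9$ and $1/2$. Hence
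$$\Sigma(z')\subseteq\Sigma^*(z):=\{\xi\in\partial\Omega:\|\xi-z\|_z\le14t\}.$$
The points $r\xi$ with $\xi\in\Sigma^*(z)$ and $1-\rho(z)<r<1$ lie in $z+15tI(z)$. Thus $\mu(\Sigma^*(z))\lesssim|I(z)|/\rho(z)$.

Take any finite family of points with $E_{1/2}W(z)>\lambda$. Going through it in order of decreasing $\rho$, select points $z_j$ with disjoint $\Sigma(z_j)$. By the above and (3.2),
$$\mu\Big(\bigcup\Sigma(z)\Big)\le\sum_j\mu(\Sigma^*(z_j))\lesssim\lambda^{-1}\sum_j\int_{\Sigma(z_j)}W\,d\mu\le\lambda^{-1}\|W\|_1.$$
Every compact subset of the level set is covered by such a union, which proves the lemma. ∎

**Lemma 3.2.** *The operator $E_{1/5}$ is bounded on $X_p$ for $1<p<\infty$. There is $p_*(n,t)>2$ such that $P_\rho$ is bounded on $X_p$ for $p\in[p_*',p_*]$.*

*Proof.* Let $p\ge2$ and $q=(p/2)'$. Then $\|f\|^2_{X_p}=\sup\int|f|^2W\rho\,dV$, where $W$ runs over the functions on $\partial\Omega$ that lie between two positive constants and satisfy $\|W\|_{L^q(\mu)}\le1$. For $h\geq 0$, (2.4) and Lemma 3.1 give
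$$\int(E_{1/4}h)^2W\rho\,dV\le\int E_{1/4}(h^2)W\rho\,dV\lesssim\int h^2(MW)\rho\,dV\lesssim\|h\|_{X_p}^2.$$
So $E_{1/4}$, and with it $E_{1/5}$, is bounded on $X_p$. By (2.4) with $s=1/5$ and duality, $E_{1/5}$ is bounded on $X_{p'}$ too.

For the second claim, it suffices to take $p>2$, because $P_\rho$ is self-adjoint. Write $h^\sharp(\zeta)=\sup_rh(r\zeta)$. Since $(\mathcal Ah)^\sharp\lesssim M(h^\sharp)$, there is $C_0(n,t)\ge1$ such that
$$\|(\mathcal Ah)^\sharp\|_{L^2(\mu)}\le C_0\|h^\sharp\|_{L^2(\mu)}.$$
Apply Lemma 2.3 to $W$ with $\Lambda=2C_0$. Then $\|U^\sharp\|_{L^2(\mu)}\le1$, that is, $\|(e^{2b})^\sharp\|_{L^q(\mu)}\le1$. If $p\le p_*(n,t)$, then $q$ is so large that Theorem 1.4 applies to $b$.

The function $F=P_\rho f$ is holomorphic, so $|F|^2\le E_{1/4}|F|^2$. Using (2.4), Lemma 2.3, Theorem 1.4 and Hölder's inequality in turn, we get
$$\int|F|^2W\rho\,dV\lesssim\int|F|^2(\mathcal AW)\rho\,dV\lesssim\int|F|^2e^{2b}\rho\,dV\lesssim\int|f|^2e^{2b}\rho\,dV\le\|f\|^2_{X_p}.\qquad∎$$

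We pass between $\Omega$ and its boundary along complex lines. For a unit vector $e$, the slice $D_e=\{\lambda\in\mathbb C:\lambda e\in\Omega\}$ is convex and lies between the discs of radii $1$ and $t$. Hence it is a Lipschitz domain with constants depending only on $t$. In polar coordinates, $\sigma$ is comparable to the measure on the unit sphere, and arc length on $\partial D_e$ is comparable to the angle. Averaging over the rotations $e\mapsto e^{i\vartheta}e$ gives
$$\int_{\partial\Omega}h\,d\sigma\sim\int_{|e|=1}\int_{\partial D_e}h(\lambda e)\,|d\lambda|\,de,\qquad h\ge0.\tag{3.3}$$

For $\lambda\in\partial D_e$ and $\Phi$ holomorphic in $D_e$, put
$$\Gamma(\lambda)=\bigcup_{0\le r<1}\Big\{\xi:|\xi-r\lambda|<\frac{1-r}{30}\Big\},\qquad N\Phi(\lambda)=\sup_{\Gamma(\lambda)}|\Phi|,\qquad\mathcal D\Phi(\lambda)=\|\Phi'\|_{L^2(\Gamma(\lambda))}.$$
We use two classical facts about planar Lipschitz domains. They hold for $1<p<\infty$, with constants depending only on $p$ and $t$.

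**(a)** If $\Phi(0)=0$, then $\|\mathcal D\Phi\|_{L^p(\partial D_e)}\sim\|N\Phi\|_{L^p(\partial D_e)}$. If these norms are finite, $\Phi$ has nontangential limits a.e. [Da, JK].

**(b)** The Cauchy integral $\mathcal Cf$ of $f\in L^p(\partial D_e)$ satisfies $\|N\mathcal Cf\|_p\lesssim\|f\|_p$ [CMM].

**Lemma 3.3.** *There is an operator $T$ which, for every $p\in[p_*',p_*]$, is a projection of $L^p(\sigma)$ onto $H^p$ with norm at most $C(n,t,p)$.*

*Proof.* For $f\in L^p(\sigma)$, define a function on $\Omega$ by
$$Lf(\lambda e)=\frac1{2\pi i}\int_{\partial D_e}\frac{\xi f(\xi e)}{(\xi-\lambda)^2}\,d\xi.$$
This does not depend on the choice of the unit vector $e$ in a given complex line. We have $Lf(\lambda e)=\Phi'(\lambda)$, where $\Phi=\lambda\,\mathcal C(f(\cdot\,e))$.

Apply the sub-mean value inequality to $|\Phi'|^2$ on the discs that form $\Gamma(\lambda)$. A point $\xi$ belongs only to discs with $1-r\sim\rho(\xi e)$. Hence $\mathcal G(Lf)(\lambda e)\lesssim\mathcal D\Phi(\lambda)$ for $\lambda\in\partial D_e$. Now (a), (b) and (3.3) yield
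$$\|Lf\|_{X_p}\lesssim\|f\|_{L^p(\sigma)}.\tag{3.4}$$

Conversely, let $G\in X_p$ be holomorphic in $\Omega$, and put $JG(z)=\int_0^1G(sz)\,ds$. The function $\Phi(\lambda)=\lambda\,JG(\lambda e)$ satisfies $\Phi(0)=0$ and $\Phi'(\lambda)=G(\lambda e)$. Fix $\lambda\in\partial D_e$. If $|\xi-r_0\lambda|<(1-r_0)/30$, then $|\xi-r\lambda|<(1-r)/10$ for all $r\in[r_0,r_0+\frac{1-r_0}{30t}]$. The integral of $r^{2n-1}/(1-r)$ over this interval is $\gtrsim1$. Therefore
$$\mathcal D\Phi(\lambda)^2\lesssim\int_0^1\frac{r^{2n-1}}{1-r}\int_{|\xi-r\lambda|<(1-r)/10}|G(\xi e)|^2\,dA(\xi)\,dr,$$
where $dA$ is planar measure.

For $\xi$ in the inner integral, (3.1) gives $\xi e+\frac1{10}I(r\lambda e)\subseteq B(r\lambda e,\frac15)$. So $|G(\xi e)|\lesssim E_{1/5}|G|(r\lambda e)$, and hence $\mathcal D\Phi(\lambda)\lesssim\mathcal G(E_{1/5}|G|)(\lambda e)$. By (a), (3.3) and Lemma 3.2, $JG$ has radial limits a.e. and
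$$\Big\|\sup_{1/2\le r<1}|JG(r\,\cdot)|\Big\|_{L^p(\sigma)}\lesssim\|G\|_{X_p}.\tag{3.5}$$
Each function $JG(r\,\cdot)$ is holomorphic near the convex compact set $\overline\Omega$, so it is a uniform limit of polynomials there. By dominated convergence, the boundary function of $JG$ belongs to $H^p$.

Set $T=JP_\rho L$. By (3.4), Lemma 3.2 and (3.5), it maps $L^p(\sigma)$ boundedly into $H^p$. If $F$ is a homogeneous polynomial of degree $k$, then $LF=(k+1)F$, $P_\rho F=F$ and $JF=F/(k+1)$. So $T$ fixes all polynomials, and therefore all of $H^p$. ∎

*Proof of Theorem 1.1.* Apply Lemma 2.1 to the operator $T$ of Lemma 3.3. The orthogonal projection onto its range is $S$. ∎

**Remark.** The same proof works if $\sigma$ is replaced by $\gamma\,d\sigma$ with any measurable $\gamma$ such that $t^{-1}\le\gamma\le t$.

*Proof of Corollary 1.5.* Since $S=TS$, the operator $S$ is a bounded projection of $L^p(\sigma)$ onto $H^p$ for every $p\in[p_0',p_0]$. Thus the spaces $H^p$ are a retract of the scale $L^p(\sigma)$. The duality statement follows because $S$ is self-adjoint. ∎

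## 4. The Bergman projection and bounds for the canonical solution of $\bar\partial u=\alpha$

To obtain the explicit range in Theorem 1.2, we do not interpolate. Instead, we apply (2.5) with a weight made from the function $Pf$ itself. Weights of this kind appear in the work of Berndtsson and Păun on holomorphic extension [BP].

**Lemma 4.1.** *Let $\Omega$ be smooth and strongly convex, with Cheng–Yau potential $\phi$. If $h\ge0$ is bounded, plurisubharmonic and of class $C^2$, then*
$$\int_\Omega\Delta_\phi h\,dV\le n\int_\Omega h\,dV.$$

*Proof.* The Kähler Laplacian $\Delta_\phi$ is symmetric with respect to $\det(\phi_{j\bar k})\,dV=e^\phi dV$. Take a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $(-\infty,1]$, and $\chi=0$ on $[2,\infty)$. The function $\eta=e^{-\phi}\chi(\phi/R)$ has compact support. By Lemma 2.2 and the identity $\Delta_\phi\phi=n$,
$$e^\phi\Delta_\phi\eta=\chi(\phi/R)\big(|\partial\phi|_\phi^2-n\big)+O(1/R)\le n+O(1/R).$$
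Hence $\int\chi(\phi/R)\Delta_\phi h\,dV\le(n+O(1/R))\int h\,dV$. Let $R\to\infty$ and use Fatou's lemma. ∎

*Proof of Theorem 1.2.* By duality, we can assume that $p>2$, and by density that $f\in C_c^\infty(\Omega)$. If smooth strongly convex domains $\Omega_j$ increase to $\Omega$, then $P_{\Omega_j}f\to Pf$ locally uniformly by Ramadanov's theorem [Ra]. In view of Fatou's lemma, we can assume that $\Omega$ is smooth and strongly convex. Then $F=Pf$ is smooth up to the boundary by Kohn's theorem [FK]. Suppose that $F\not\equiv0$.

Put $\psi=(p-2)\log|F|$ and $Y=|F|^{p-2}F$. Denote the norm in $L^2(e^{-\psi})$ by $\|\cdot\|_\psi$. The function $\psi$ is plurisubharmonic, $\|Y\|^2_\psi=\|F\|_p^p$, and
$$|\bar\partial Y|_\phi^2e^{-\psi}=\frac{(p-2)^2}4|F|^{p-2}|\partial F|_\phi^2=\Big(1-\frac2p\Big)^2\Delta_\phi|F|^p.$$
Let $G$ be the orthogonal projection of $Y$ onto the holomorphic functions in $L^2(e^{-\psi})$. By (2.5) and Lemma 4.1, $\|Y-G\|_\psi^2\le\theta\|F\|_p^p$. Therefore
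$$\|G\|_\psi^2\ge(1-\theta)\|F\|_p^p.$$
Since $F$ is bounded, $G\in L^2(\Omega)$. So
$$\|G\|_\psi^2=\int Y\overline Ge^{-\psi}dV=\int F\overline G\,dV=\int f\overline G\,dV\le\|G\|_\psi\Big(\int|f|^2|F|^{p-2}dV\Big)^{1/2}.$$
Combining the last two bounds with Hölder's inequality gives $(1-\theta)\|F\|_p^p\le\|f\|_p^2\|F\|_p^{p-2}$, as required. ∎

*Proof of Corollary 1.6.* For $p=2$, this is (2.6) with $\omega=1$. Let $p>2$, and let $b$ be as in Theorem 1.4. Since $Pu=0$, we have $\Pi_{-1}(e^bu)=0$, and (2.7) gives $\|P(e^bu)\|_2\le\frac14\|e^bu\|_2$. By (2.6),
$$\|(I-P)(e^bu)\|_2\le C_1\big\|e^b|\alpha|_*\big\|_2+\tfrac14\|e^bu\|_2.$$
Adding these bounds, we get
$$\|e^bu\|_2\le2C_1\big\|e^b|\alpha|_*\big\|_2.\tag{4.1}$$

By (2.3) and Schur's test, $\mathcal A$ has norm at most $C_0(n)$ in $L^2(\Omega)$, where $C_0\geq 1$. Let $q=(p/2)'$. Take $W$ on $\Omega$ that lies between two positive constants and satisfies $\|W\|_q\le1$. Lemma 2.3 with $\Lambda=2C_0$ gives $b$ with $\|e^{2b}\|_q\le1$. If $p\le p_1(n)$, this $b$ is admissible in (4.1). By (2.4),
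$$\int(E_{1/4}|u|^2)W\,dV\lesssim\int|u|^2e^{2b}dV\lesssim\big\||\alpha|_*\big\|_p^2.$$
Taking the supremum over $W$, we obtain
$$\int(E_{1/4}|u|^2)^{p/2}dV\lesssim\big\||\alpha|_*\big\|_p^p.\tag{4.2}$$

It remains to use interior regularity. Fix $z$. Since $I(z)$ is balanced, John's theorem provides complex linear coordinates in which $\mathbb B\subseteq I(z)\subseteq\sqrt{2n}\,\mathbb B$. Take a cutoff $\chi$ that equals $1$ on $B(z,\frac16)$ and is supported in $B(z,\frac14)$. Then $\chi u$ is the convolution of $\chi\alpha+u\,\bar\partial\chi$ with the Bochner–Martinelli kernel. This kernel is locally integrable, and bounded outside each neighborhood of the origin. Hence
$$E_{1/8}|u|^p(z)\lesssim E_{1/4}|\alpha|_*^p(z)+\big(E_{1/4}|u|^2(z)\big)^{p/2}.$$
We integrate in $z$ and use (4.2). By (2.4), $\int h\lesssim\int E_{1/8}h$ and $\int E_{1/4}h\lesssim\int h$ for $h\ge0$, so the corollary follows. ∎

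## 5. Appendix: cones over a sector

For $n\ge2$ and $0<\beta<\pi/2$, consider the convex domain
$$\Omega_\beta=\{(z,w)\in\mathbb C\times\mathbb C^{n-1}:\ |z|<1,\ |\arg z|<\beta,\ |w|<\operatorname{Re}z\}.$$
Let $\nu$ be either volume on $\Omega_\beta$ or surface measure on its boundary. In $\{|z|<1\}$, the image of $\nu$ under the map $(z,w)\mapsto z=re^{i\vartheta}$ is a constant multiple of $r^{d-1}dr\,d\kappa(\vartheta)$, where
$$d\kappa=\cos^{d-2}\vartheta\,d\vartheta+\frac{\epsilon\cos^{d-1}\beta}{\sqrt2\,(d-1)}(\delta_\beta+\delta_{-\beta}),\qquad|\vartheta|\le\beta.$$
Here $(d,\epsilon)=(2n,0)$ for volume and $(d,\epsilon)=(2n-1,1)$ for surface measure. The point masses come from the two flat faces. Put $\widehat\kappa(\xi)=\int\cos(\xi\vartheta)\,d\kappa$.

**Proposition 5.1.** *Suppose $\widehat\kappa(\xi)=0$ for some $\xi\in(0,d)$, and define $p$ by $1-2/p=\xi/d$. Then $F=z^{-d/p}$ is not in $L^p(\nu)$, but it is the Bergman (respectively, Szegő) projection of a bounded function.*

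*Proof.* We have $F\in L^2(\nu)\setminus L^p(\nu)$. Also, $F$ is the $L^2$ limit of $(z+a)^{-d/p}$ as $a\downarrow0$, so it lies in the range of the projection.

Let $G$ be a polynomial and $G_0(z)=G(z,0)$. The measure $\nu$ is invariant under $w\mapsto e^{i\tau}w$. Hence $\int G\overline F\,d\nu=\int G_0\overline F\,d\nu$ and $\|G_0\|_1\le\|G\|_1$. Put $\Phi(z)=\int_0^zG_0(\lambda)\lambda^{d/p'-1}d\lambda$. Since $d/p'-d/p=\xi$ and $\kappa$ is even, for $R\in(\frac12,1)$ we have
$$\int_{|z|<R}G_0\overline F\,d\nu=c\int e^{-i\xi\vartheta}\Phi(Re^{i\vartheta})\,d\kappa=c\int e^{-i\xi\vartheta}\big(\Phi(Re^{i\vartheta})-\Phi(R)\big)\,d\kappa.$$
The last expression is $O\big(\int_{-\beta}^\beta|G_0(Re^{i\vartheta})|\,d\vartheta\big)$. On $\{|z|\ge R\}$, the function $F$ is bounded. Averaging in $R$, we get
$$\Big|\int G\overline F\,d\nu\Big|\lesssim\|G\|_{L^1(\nu)}.$$
By the Hahn–Banach theorem, there is $f\in L^\infty(\nu)$ such that $f-F$ is orthogonal to all polynomials. Polynomials are dense in $H^2$ by definition, and in the Bergman space of a bounded convex domain by dilation. So $F$ is the projection of $f$. ∎

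*Proof of Theorem 1.3.* Since $\widehat\kappa(0)>0$, a zero is found by locating a negative value. The derivative of $\cos^{d-1}\vartheta\,\sin((d-1)\vartheta)$ is $(d-1)\cos^{d-2}\vartheta\,\cos(d\vartheta)$. Therefore
$$\widehat\kappa(d)=\frac{2\cos^{d-1}\beta}{d-1}\Big(\sin((d-1)\beta)+\frac\epsilon{\sqrt2}\cos(d\beta)\Big).$$
If $d\ge4$, this is negative for $\beta=3\pi/(2d)$. The remaining case is $d=3$, $\epsilon=1$. There we take $\beta=\pi/2-a$, and the bracket equals $\sin2a-2^{-1/2}\sin3a$, which is negative for small $a>0$. So Proposition 5.1 gives a finite $p$ for both projections in every dimension $n\ge2$. The bound $1-2/p<5/\sqrt n$ is automatic if $n\le25$.

For $n>25$, take $\beta=d^{-1/2}$ and $\xi_1=3\pi/(2\beta)$. Then $\frac12<\cos^{d-2}\vartheta\le1$ on $[0,\beta]$. The positive and negative parts of $\cos(\xi_1\vartheta)$ have integrals $1/\xi_1$ and $2/\xi_1$ over this interval, and $\cos(\xi_1\beta)=0$. Hence $\widehat\kappa(\xi_1)<0$. So $\widehat\kappa$ has a zero $\xi$ with
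$$0<\frac\xi d<\frac{3\pi}{2\sqrt d}<\frac5{\sqrt n}<1.$$

It remains to construct the smooth example. Let $\Omega\subset\mathbb C^n$, $p$, and $f\in L^\infty(\Omega)$ be such that $Pf\notin L^p$, and extend $f$ by zero. Write $\overline\Omega=\bigcap_j\{\ell_j\le0\}$ with real affine functions $\ell_j$. Let $\chi\geq 0$ be smooth, convex, and zero exactly on $(-\infty,0]$. If $a_j>0$ decay fast enough, then $\psi=\sum a_j\chi(\ell_j)$ is smooth and convex, and it vanishes exactly on $\overline\Omega$. The domain
$$\widetilde\Omega=\{(x,\tau)\in\mathbb C^n\times\mathbb C:\psi(x)+|\tau|^2<1\}$$
is smooth, bounded and convex.

Its Bergman projection sends $f(x)\tau^k$ to $F_k(x)\tau^k$, where $F_k$ is the Bergman projection of $f$ on $\{\psi<1\}$ with the weight $(1-\psi)^{k+1}$. Moreover,
$$\|h(x)\tau^k\|^p_{L^p(\widetilde\Omega)}=c_k\int_{\psi<1}|h|^p(1-\psi)^{1+kp/2}dV.$$
Suppose this projection is bounded on $L^p(\widetilde\Omega)$. Then $\{F_k\}$ is bounded in $L^p(\Omega)$. For every polynomial $G$, the Cauchy–Schwarz inequality gives
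$$\Big|\int_\Omega(F_k-f)\overline G\,dV\Big|\le\|f\|_2\Big(\int_{0<\psi<1}|G|^2(1-\psi)^{k+1}dV\Big)^{1/2}\to0.$$
So a weak limit point of $\{F_k\}$ in $L^p(\Omega)$ equals $Pf$. This contradicts $Pf\notin L^p$. ∎
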